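# A Jerrum–Sinclair theorem for hypertrees and linear matroid parity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Jerrum–Sinclair theory of approximate counting from graph matchings to linear matroid parity with determinantal weights. We obtain an FPRAS for the rooted spanning hyperforests of every 3-uniform hypergraph, at every fixed positive activity. For 4-uniform hypergraphs this is impossible unless NP = RP. We also count and sample spanning hypertrees in time polynomial in the ratio of three-component hyperforests to hypertrees, which gives an FPRAS for every Steiner triple system. These results follow from one spectral gap bound, valid for the squared amplitudes of any fermionic Gaussian state. Its proof replaces canonical paths by an inequality for Wronskians of multiaffine polynomials.

## 1. Introduction

A *3-graph* is a 3-uniform hypergraph $H=(V,E)$; write $n=|V|$. A *hyperforest* is an acyclic set $F\subseteq E$. It has $n-2|F|$ components, counting isolated vertices, and each has odd size. It is a *spanning hypertree* if it has one component. A *rooted* hyperforest has one marked vertex in each component.

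Caracciolo, Masbaum, Sokal and Sportiello [1] used a Pfaffian to decide whether a spanning hypertree exists. Unlike Kirchhoff's determinant, this Pfaffian counts trees with signs, and exact counting is #P-complete. They asked whether hypertrees can be optimized efficiently, and for which 3-graphs the Pfaffian can be used to count them.

Hypertrees are a case of linear matroid parity [2], and Iwata and Kobayashi [3] have since solved the optimization problem. We address counting, allowing a small relative error. An *FPRAS* is a randomized algorithm that achieves relative error $\varepsilon$ with probability at least $3/4$, in time polynomial in the input size and $1/\varepsilon$.

### Previous results

- Goodall and de Mier [4] and Matoya and Oki [5] count exactly in "Pfaffian" classes, where all signs can be made equal. For general Steiner triple systems, [4] gives a lower bound on the number of hypertrees.
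- Jerrum and Sinclair [6] gave an FPRAS for all matchings of any graph. They also counted perfect matchings in time polynomial in the ratio of near-perfect to perfect matchings.
- That ratio condition was removed for bipartite graphs by Jerrum, Sinclair and Vigoda [7], and for all graphs by OpenAI in 2026 (see [8]). This covers the 3-graphs whose edges all share a vertex.
- Chen and Liu [9] gave an FPRAS for the common bases of two matroids, including log-concave weights. This is the bipartite case of matroid parity.
- McQuillan [10] extended the Jerrum–Sinclair argument to "windable" constraints. The spanning-tree constraint is not windable, since the graphic matroid of $K_4$ is not strongly base-orderable.

Hypertrees combine a matroid constraint with a non-bipartite pairing. To my knowledge, neither Jerrum–Sinclair result was known in this setting.

### New results

Partition $[2m]$ into *lines* $\{2k-1,2k\}$. A line is a *defect* of $U\subseteq[2m]$ if it meets $U$ in exactly one element. Given nonnegative weights $w(U)$, let $Z_d$ be the total weight of the sets with $d$ defects. Assume $Z_0>0$ and put
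$$R=Z_2/Z_0 .$$
Let $\mu$ be the distribution on defect-free sets proportional to $w$.

We consider *Gaussian* weights, defined in Section 3. They include:

- the squared maximal minors $|\det B_U|^2$ of any complex matrix with an even number of rows;
- the squared principal Pfaffians $|\operatorname{Pf}A_U|^2$ of any complex skew-symmetric matrix.

For a totally unimodular $B$ of full row rank, $Z_0$ is the number of parity bases of its matroid.

The *worm chain* runs on the family $\Omega$ of sets of positive weight with zero or two defects. From $U$ it makes two moves.

1. Choose uniformly a set $S$ with exactly one defect and $|S\triangle U|=1$.
2. Go to $S\triangle t$, choosing $t\in[2m]$ with probability proportional to $w(S\triangle t)$.

**Theorem 1.** *Let $w$ be Gaussian.*

*(a) The worm chain has spectral gap at least $\dfrac1{18(m+2R)^2}$.*

*(b) Suppose we are given an oracle for $w$, a defect-free set of positive weight, a bound $\bar R\ge R$, and a bound $e^{D}$ on the ratio of any two positive weights. Then in time $\operatorname{poly}(m,\bar R,D,1/\varepsilon)$ we can sample from $\mu$ within total variation distance $\varepsilon$, and estimate $Z_0$ within relative error $\varepsilon$ with probability at least $3/4$.*

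The next theorem has no ratio hypothesis. Let $B$ be a rational $n\times2m$ matrix with columns $b_j$, and let $\lambda_1,\dots,\lambda_m>0$ be rational. For a set $X$ of lines, let $B_X$ consist of their $2|X|$ columns, and put
$$\nu(X)=\det(B_X^{\mathsf T}B_X)\prod_{k\in X}\lambda_k .$$
Let $\beta\ge1$ bound all the numbers $\|b_j\|^2$ and $\lambda_k\|b_j\|^2$. *Glauber dynamics* chooses a uniform line $k$ and moves from $X$ to $X\triangle k$ with probability $\frac12\min\{1,\nu(X\triangle k)/\nu(X)\}$.

**Theorem 2.** *Glauber dynamics for $\nu$ has spectral gap at least $1/\operatorname{poly}(m,n,\beta)$. The sum $\sum_X\nu(X)$ has a randomized approximation scheme running in time polynomial in the input size, $\beta$ and $1/\varepsilon$.*

When the columns are coordinate vectors, this is the Jerrum–Sinclair monomer–dimer theorem.

**Theorem 3.** *Let $H$ be a 3-graph on $n$ vertices.*

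*(a) For rational $\lambda>0$, the rooted hyperforest partition function*
$$\mathcal Z_H(\lambda)=\sum_{F\text{ hyperforest}}\lambda^{|F|}\prod_{C\text{ component of }F}|C|$$
*has a randomized approximation scheme running in time polynomial in the input size, $\lambda$ and $1/\varepsilon$.*

*(b) Fix $\delta>0$, and let $s$ be the largest size of a hyperforest. There is an FPRAS for the number of rooted hyperforests with exactly $j$ edges, for every $j\le(1-\delta)s$.*

*(c) Let $N_c$ count the hyperforests with $c$ components, and suppose $N_1>0$. Given $\rho\ge N_3/N_1$, spanning hypertrees can be approximately counted and sampled in time $\operatorname{poly}(n,\rho,1/\varepsilon)$.*

*(d) Suppose $n$ is odd and every partition of $V$ into three odd parts has an edge meeting all three parts. Then $N_1$ has an FPRAS. This applies to every Steiner triple system.*

The method also enlarges the known tractable region of the eight-vertex model.

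**Theorem 4.** *The eight-vertex model on arbitrary 4-regular graphs has an FPRAS for positive rational weights satisfying*
$$a+d\le b+c,\qquad b+d\le a+c,\qquad c+d\le a+b .$$

Cai, Liu, Lu and Yu [11] needed the additional windability condition that each of $a^2,b^2,c^2,d^2$ is at most the sum of the other three. It fails, for example, at $(9,5,5,1)$. The six-vertex case $d=0$ is due to Chen and Liu [9].

**What is not proved.** I do not obtain an FPRAS for spanning hypertrees of arbitrary 3-graphs, where $N_3/N_1$ can be exponential. The results here therefore do not subsume those of [8, 9].

## 2. Two inequalities for multiaffine polynomials

A polynomial in $\mathbb C[z_1,\dots,z_m]$ is *multiaffine* if it has degree at most one in each variable. Its norm $\|f\|$ is the Euclidean norm of its coefficient vector. For $r$ of degree at most two in each variable, define the weak-product norm
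$$\|r\|_*=\inf\Big\{\sum_i\|f_i\|\,\|g_i\|:\ r=\sum_i f_ig_i,\ \ f_i,g_i\text{ multiaffine}\Big\}.$$
It is homogeneous and satisfies the triangle inequality.

In this section we expand in the last variable, writing $f=f_0+z_mf_1$ and $r=r_0+z_mr_1+z_m^2r_2$. If $r=\sum f_ig_i$, then $r_0=\sum f_{i0}g_{i0}$ and $r_2=\sum f_{i1}g_{i1}$. By Cauchy–Schwarz,
$$\|r_0\|_*+\|r_2\|_*\le\|r\|_*. \tag{1}$$

**Lemma 5.** *For multiaffine $f$ and $g$, we have $\|fg\|_*=\|f\|\,\|g\|$.*

The proof chooses a basis for one variable in which $f$ and $g$ split their norms in the same proportion. This idea comes from the adaptive single-qubit measurements of Gupta, He and O'Donnell [12].

*Proof.* We must show that $\|f\|=\|g\|=1$ and $fg=\sum f_ig_i$ imply $\sum\|f_i\|\|g_i\|\ge1$. We use induction on $m$. For $m=0$ this is the triangle inequality.

For multiaffine $u$, put $u^\theta=u_0\cos\theta+u_1\sin\theta$, and write $\theta'=\theta+\pi/2$. Then
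$$\|u^\theta\|^2+\|u^{\theta'}\|^2=\|u\|^2 .$$
Comparing the three coefficients in $z_m$ shows that $f^\theta g^\theta=\sum f_i^\theta g_i^\theta$ for every $\theta$.

The continuous function $\|f^\theta\|^2-\|g^\theta\|^2$ is negated when $\theta$ is replaced by $\theta'$. It therefore vanishes at some $\theta$, and also at $\theta'$. For this $\theta$, induction and Cauchy–Schwarz give
$$
\begin{aligned}
1&=\|f^\theta\|\|g^\theta\|+\|f^{\theta'}\|\|g^{\theta'}\|\\
&\le\sum_i\big(\|f_i^\theta\|\|g_i^\theta\|+\|f_i^{\theta'}\|\|g_i^{\theta'}\|\big)
\le\sum_i\|f_i\|\|g_i\|.\qquad\square
\end{aligned}
$$

Let $W_k(f,g)=f\,\partial_kg-g\,\partial_kf$ be the Wronskian in $z_k$. If all Wronskians vanish, then $f$ and $g$ are linearly dependent. The following quantitative version replaces canonical paths.

**Lemma 6 (Wronskian inequality).** *For multiaffine $f$ and $g$,*
$$\sqrt{\|f\|^2\|g\|^2-|\langle f,g\rangle|^2}\ \le\ \sum_{k=1}^m\|W_k(f,g)\|_* .$$

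*Proof.* We use induction on $m$. If $f$ and $g$ are linearly dependent, as they are when $m=0$, the left side is zero.

Otherwise, note that an invertible linear change of the pair $(f,g)$ multiplies both sides by the modulus of its determinant. So we may assume that $f,g$ are orthonormal. After a further unitary change, the Gram matrix of $f_0,g_0$ is diagonal. Thus $f_0\perp g_0$, and hence $f_1\perp g_1$. Choose $\sigma,\tau\in[0,\pi/2]$ with
$$\|f_0\|=\cos\sigma,\quad\|f_1\|=\sin\sigma,\quad\|g_0\|=\cos\tau,\quad\|g_1\|=\sin\tau .$$

For $k<m$, the coefficients of $z_m^0$ and $z_m^2$ in $W_k(f,g)$ are $W_k(f_0,g_0)$ and $W_k(f_1,g_1)$. By (1) and induction,
$$\sum_{k<m}\|W_k(f,g)\|_*\ge\cos\sigma\cos\tau+\sin\sigma\sin\tau=\cos(\sigma-\tau).$$
Also $W_m(f,g)=f_0g_1-g_0f_1$. By Lemma 5 and the triangle inequality,
$$\|W_m(f,g)\|_*\ge|\cos\sigma\sin\tau-\cos\tau\sin\sigma|=|\sin(\sigma-\tau)| .$$
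Since $|\sigma-\tau|\le\pi/2$, these two bounds sum to at least $1$. $\square$

## 3. The spectral gap

### Gaussian weights

Let $\mathcal F$ be the exterior algebra on $e_1,\dots,e_{2m}$. It has basis $e_U=\bigwedge_{j\in U}e_j$, with factors in increasing order, and unit $\mathbf 1=e_\varnothing$. Let $c_j$ be left multiplication by $e_j$, and let $a_j$ be its adjoint. Writing $\{u,v\}=uv+vu$, we have
$$\{a_i,c_j\}=\delta_{ij},\qquad\{a_i,a_j\}=\{c_i,c_j\}=0 .$$
Let $\Gamma$ be the set of all $a_j$ and $c_j$.

A vector is *Gaussian* if it has the form $\psi=u_1\cdots u_{2r}\mathbf 1$ with every $u_i\in\operatorname{span}\Gamma$. A *Gaussian weight* is $w(U)=|\psi_U|^2$ for such a vector. We use two standard facts.

**(G1)** If $\omega$ is a 2-form and $v_1,\dots,v_{2r}$ are 1-forms, then $v_1\wedge\dots\wedge v_{2r}\wedge\exp\omega$ is Gaussian.

It suffices to check this for $\exp\omega$. Write $\exp\omega=\prod_i(1+c_iu_i)\mathbf 1$, where $u_i=\sum_{j>i}\omega_{ij}c_j$, and apply the factors in decreasing order of $i$. On vectors not involving $e_i$, the operator $1+c_iu_i$ agrees with $(c_i+a_i)(c_i+u_i)$. This proves (G1), and it covers the minors and Pfaffians listed in the introduction.

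**(G2)** Restricting a Gaussian weight to the sets that contain $j$, or to those that avoid $j$, gives a Gaussian weight. Indeed, the two projections are $c_ja_j$ and $a_jc_j$.

### Three identities

On the ordinary tensor product $\mathcal F\otimes\mathcal F$, define
$$\Lambda=\sum_{\gamma\in\Gamma}\gamma\otimes\gamma^* .$$
For $u\in\operatorname{span}\Gamma$ we have $\sum_\gamma\{u,\gamma\}\gamma^*=u$. For $u,v\in\operatorname{span}\Gamma$, expand
$$u\gamma\otimes v\gamma^*=(\{u,\gamma\}-\gamma u)\otimes(\{v,\gamma^*\}-\gamma^*v)$$
and sum over $\gamma$. This gives
$$(u\otimes v)\Lambda=\Lambda(u\otimes v)+uv\otimes1-1\otimes uv. \tag{2}$$

Since $u^2$ is a scalar, $u\otimes u$ commutes with $\Lambda$. Also $\Lambda(\mathbf 1\otimes\mathbf 1)=0$. We obtain Cartan's classical identity:
$$\Lambda(\psi\otimes\psi)=0\qquad\text{for every Gaussian }\psi. \tag{3}$$

Define a linear map $\Pi$ from $\mathcal F$ to multiaffine polynomials as follows. If $U$ is the union of the lines in $X$, put $\Pi e_U=\prod_{k\in X}z_k$. If $U$ has a defect, put $\Pi e_U=0$. For the line with elements $i=2k-1$ and $j=2k$, a check on basis vectors gives
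$$\Pi c_i=z_k\Pi a_j,\qquad \Pi c_j=-z_k\Pi a_i,\qquad \Pi a_ja_i=\partial_k\Pi. \tag{4}$$

Define a linear map $\Theta$ by $\Theta(\phi\otimes\chi)=\Pi\phi\cdot\Pi\chi$. By (4), the four operators belonging to line $k$ contribute
$$z_k\big(\Pi a_j\phi\,\Pi a_i\chi+\Pi a_i\phi\,\Pi a_j\chi-\Pi a_i\phi\,\Pi a_j\chi-\Pi a_j\phi\,\Pi a_i\chi\big)=0$$
to $\Theta\Lambda(\phi\otimes\chi)$. Hence
$$\Theta\Lambda=0. \tag{5}$$

### Proof of Theorem 1(a)

**The Dirichlet form.** Let $\mathcal O$ be the family of sets with exactly one defect. A defect-free set has $2m$ neighbours in $\mathcal O$, and a two-defect set has four.

The worm chain is the two-block Gibbs sampler for adjacent pairs $(U,S)\in\Omega\times\mathcal O$, weighted by $w(U)$. It is therefore reversible, with nonnegative spectrum. Its stationary distribution $\pi$ gives mass $2m\,w(U)/M$ to a defect-free set and $4w(U)/M$ to a two-defect set, where
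$$M=2mZ_0+4Z_2=2KZ_0,\qquad K=m+2R .$$

Fix a real function $h$ on $\Omega$, shifted so that $\mathbb E_\mu h=0$. For $S\in\mathcal O$, let $g(S)$ be the $w$-weighted mean of $h$ over the neighbours of $S$. Set $h$ and $g$ to zero wherever they are undefined, and regard both as diagonal operators on $\mathcal F$.

Let $\mathcal O_i$ consist of the sets in $\mathcal O$ that meet their defective line in $\{i\}$. Put
$$
\mathcal E_i=\sum_{S\in\mathcal O_i}\sum_t w(S\triangle t)\big(h(S\triangle t)-g(S)\big)^2,
\qquad
M_i=\sum_{S\in\mathcal O_i}\sum_t w(S\triangle t).
$$
Then $\sum_iM_i=M$. The Dirichlet form of the chain at $h$ is $\mathcal E/M$, where $\mathcal E=\sum_i\mathcal E_i$.

**The key estimate.** Define the multiaffine polynomials
$$p=\Pi\psi,\qquad q=\Pi h\psi,\qquad p_{ij}=\Pi a_ia_j\psi,\qquad q_{ij}=\Pi a_ia_jh\psi .$$
By (3), subtracting $(g\otimes1)\Lambda(\psi\otimes\psi)$ changes nothing, so
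$$\Lambda(h\psi\otimes\psi)=\sum_{\gamma\in\Gamma}(\gamma h-g\gamma)\psi\otimes\gamma^*\psi .$$
Apply $\Theta(a_i\otimes a_j)$ to both sides. Using (2) and (5) on the left gives
$$q_{ij}\,p-q\,p_{ij}=\sum_{\gamma\in\Gamma}\Pi a_i(\gamma h-g\gamma)\psi\ \cdot\ \Pi a_j\gamma^*\psi. \tag{6}$$

For any $\phi\in\mathcal F$ we have $\|\Pi a_i\phi\|^2=\sum_{S\in\mathcal O_i}|\phi_S|^2$. For fixed $S$ and $t$, one of $(a_t\phi)_S$ and $(c_t\phi)_S$ is $\pm\phi_{S\triangle t}$ and the other is zero. Therefore
$$\sum_\gamma\|\Pi a_i(\gamma h-g\gamma)\psi\|^2=\mathcal E_i,\qquad\sum_\gamma\|\Pi a_j\gamma^*\psi\|^2=M_j .$$
Applying Cauchy–Schwarz to (6) yields
$$\|q_{ij}\,p-q\,p_{ij}\|_*\le\sqrt{\mathcal E_iM_j}. \tag{7}$$

**Defect-free sets.** Let $V_d$ be the sum of $w(U)h(U)^2$ over the sets with $d$ defects. Then $\|p\|^2=Z_0$, $\|q\|^2=V_0$ and $\langle p,q\rangle=0$.

If $\{i,j\}$ is line $k$, in either order, then by (4) the left side of (7) is $\|W_k(p,q)\|_*$. Write $\bar\imath$ for the partner of $i$ in its line. Lemma 6 gives
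$$2\sqrt{Z_0V_0}\le2\sum_k\|W_k(p,q)\|_*\le\sum_i\sqrt{\mathcal E_iM_{\bar\imath}}\le\sqrt{\mathcal EM}.$$
Thus
$$Z_0\operatorname{Var}_\mu h=V_0\le\tfrac12K\mathcal E. \tag{8}$$

**Two-defect sets.** Now let $i<j$ lie in different lines. Lemma 5 and (7) give
$$\|q_{ij}\|\sqrt{Z_0}\le\sqrt{V_0}\,\|p_{ij}\|+\sqrt{\mathcal E_iM_j}.$$
Summed over these pairs, $\|p_{ij}\|^2$ gives $Z_2$ and $\|q_{ij}\|^2$ gives $V_2$. Squaring and summing, we get
$$Z_0V_2\le2V_0Z_2+2\mathcal EM .$$
With (8), this gives $V_2\le(R+4)K\mathcal E$. Finally,
$$M\operatorname{Var}_\pi h\le2mV_0+4V_2\le(m+4R+16)K\mathcal E\le18K^2\mathcal E .$$
This is the claimed spectral gap. $\square$

### Proof of Theorem 1(b)

We have $\log(1/\pi_{\min})=O(m+D)$, so the chain mixes in polynomial time. Under $\pi$, a set is defect-free with probability $m/K$, and then has law $\mu$. Rejection sampling gives the sampler.

For counting we need to fix lines without increasing $R$ too much. Draw $U\sim\mu$, and let $w^{(k)}$ be $w$ restricted to the sets that agree with $U$ on the first $k$ lines. This weight is Gaussian by (G2). Write $Z_d^{(k)}$ for its defect sums.

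Each pattern on the first $k$ lines is drawn with probability $Z_0^{(k)}/Z_0$, and each two-defect set agrees with at most one pattern. Hence
$$\mathbb E\big[Z_2^{(k)}/Z_0^{(k)}\big]\le R .$$
By Markov's inequality, with probability at least $0.99$ all these ratios are at most $100m\bar R$.

Let $r_k=Z_0^{(k)}/Z_0^{(k-1)}$, the conditional probability of the outcome observed on line $k$. Then $\Pr[r_k<1/(100m)]\le1/(100m)$. So with probability at least $0.99$, every $r_k$ is at least $1/(100m)$.

When both events hold, polynomially many samples for $w^{(k-1)}$, from chains started at $U$, estimate $r_k$ within relative error $\varepsilon/(4m)$, with failure probability at most $1/(100m)$. Substitute these estimates into
$$Z_0=w(U)\Big/\prod_{k=1}^m r_k .$$
The total sampling error can be made smaller than $0.01$, so the algorithm succeeds with probability greater than $3/4$. $\square$

## 4. Proof of Theorem 2

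Multiply the first column of line $k$ by $\sqrt{\lambda_k}$, and add a zero row if necessary to make $n$ even. All squared minors remain rational. Let $L=B^{\mathsf T}B$ for the rescaled matrix, and let $\hat X$ be the union of the lines in $X$. Then $\nu(X)=\det L_{\hat X}$. Since Gram determinants are squared volumes,
$$\det L_{S\cup j}\le\beta\det L_S. \tag{9}$$

**A Gaussian weight with small ratio.** Add $n$ new lines $\{x_i,y_i\}$, one for each row. Put
$$v_i=e_{x_i}+\sum_jB_{ij}e_j,\qquad
\psi=v_1\wedge\dots\wedge v_n\wedge\exp\Big(\sum_{i<j}e_{y_i}\wedge e_{y_j}\Big).$$
This vector is Gaussian by (G1).

Describe a set by a triple $(S,I,J)$ listing its original elements, its $x$-elements and its $y$-elements. A skew matrix of even order with all entries above the diagonal equal to $1$ has Pfaffian $1$. So, writing $\mathrm{Id}_I$ for the columns $I$ of the identity matrix,
$$w(S,I,J)=\det[B_S\mid \mathrm{Id}_I]^2$$
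if $|S|+|I|=n$ and $|J|$ is even, and the weight is zero otherwise. By Cauchy–Binet,
$$\sum_I\det[B_S\mid\mathrm{Id}_I]^2=\det L_S .$$

Let $\operatorname{pr}(S,I,J)$ be the set of original lines contained in $S$. The defect-free sets above $X$ have $S=\hat X$ and $I=J$, and $|I|=n-2|X|$ is automatically even. Their total weight is $\nu(X)$. Hence $Z_0=\sum_X\nu(X)$.

Given $X$, there are at most $(2m+n+1)^2$ choices of $(S,I\triangle J)$ with at most two defects. By (9), each carries total weight at most $\beta^2\nu(X)$. Therefore
$$\sum_{U\in\Omega:\ \operatorname{pr}U=X}w(U)\le C\,\nu(X),\qquad C=(2m+n+1)^2\beta^2. \tag{10}$$
In particular $R\le C$. Theorem 1(b), started at $(\varnothing,[n],[n])$, gives the approximation scheme.

**Glauber dynamics.** Given a real function $f$ on the support of $\nu$, apply (8) to $h=f\circ\operatorname{pr}$. Write each local variance in $\mathcal E$ as a sum over pairs. Two sets at distance two have at most two common neighbours, so
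$$\mathcal E\le2\sum_{|U\triangle U'|=2}\min\{w(U),w(U')\}\,\big(h(U)-h(U')\big)^2,$$
where the sum is over unordered pairs in $\Omega$. Each $U$ has at most $4(m+n)^2$ partners, and the projections of partners differ in at most two lines. By (10),
$$\mathcal E\le8(m+n)^2C\sum_{|X\triangle X'|\le2}\min\{\nu(X),\nu(X')\}\,\big(f(X)-f(X')\big)^2 .$$

Join $X$ to $X'$ by at most two single-line moves, performing deletions first. By (9), every set on this path has weight at least $\beta^{-2}\min\{\nu(X),\nu(X')\}$. Each single-line move lies on $O(m)$ such paths. Together with (8), this gives
$$Z_0\operatorname{Var}f\le\operatorname{poly}(m,n,\beta)\sum_{|Y\triangle Y'|=1}\min\{\nu(Y),\nu(Y')\}\,\big(f(Y)-f(Y')\big)^2,$$
where the variance is under $\nu/Z_0$. The last sum is $2mZ_0$ times the Dirichlet form of Glauber dynamics. $\square$

## 5. Proof of Theorem 3

Let $m=|E|$. Give each edge $\{x,y,z\}$ the two columns $\mathbf 1_x-\mathbf 1_y$ and $\mathbf 1_x-\mathbf 1_z$. The resulting matrix $B$ is the incidence matrix of a multigraph. A set of triples is a hyperforest exactly when its graph edges form a forest, and the components are the same.

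**(a)** By Cauchy–Binet, $\det(B_F^{\mathsf T}B_F)$ counts the choices of one root in each component if $F$ is a hyperforest, and is zero otherwise. Apply Theorem 2 with $\beta=2\max\{1,\lambda\}$.

**(b)** We follow the corresponding argument in [6], for which we need a Heilmann–Lieb theorem. Let $\alpha_j$ count the rooted hyperforests with $j$ edges. We claim that $\sum_j\alpha_jx^j$ has only negative real zeros.

For $\operatorname{Re}t>0$ and $\operatorname{Re}y_i\ge0$,
$$\sum_St^{\,n-|S|}\det(B_S^{\mathsf T}B_S)\prod_{i\in S}y_i=\det\Big(t\,\mathrm{Id}+\sum_iy_ib_ib_i^{\mathsf T}\Big)\ne0,$$
because the matrix has positive definite Hermitian part.

We now use an Asano-type contraction. Suppose $A_0+A_1y+A_2y'+A_3yy'$ has no zero with $\operatorname{Re}y,\operatorname{Re}y'\ge0$. Then $A_0\neq0$, and also $A_0+A_3\ne0$. For if $A_3=-A_0$, setting $y'=y$ gives a quadratic whose roots have product $-1$, and one of these roots has nonnegative real part.

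Contracting each line in this way gives $\sum_j\alpha_jt^{n-2j}\ne0$ for $\operatorname{Re}t>0$. This proves the claim.

By Newton's inequalities, $\ell_j=\alpha_{j-1}/\alpha_j$ is nondecreasing in $j$. Also $1\le\alpha_j\le(4m)^j$ for $0\le j\le s$. Hence
$$\ell_j^{\,s-j+1}\le\alpha_{j-1}/\alpha_s\le(4m)^s .$$
For $1\le j\le(1-\delta)s$ it follows that $1/(4m)\le\ell_j\le(4m)^{1/\delta}$.

At activity $\ell_j$, the size $j$ is a mode of $|F|$, so it has probability at least $1/(s+1)$. Cover the interval $[1/(4m),(4m)^{1/\delta}]$ by a geometric grid of ratio $1+1/n$. At some grid point, size $j$ has probability $\Omega(1/n)$. Find such a point $\lambda$ by sampling, and estimate
$$\alpha_j=\lambda^{-j}\,\mathcal Z_H(\lambda)\,\Pr_\lambda\big[|F|=j\big].$$

**(c)** Here $n$ is odd. Delete one row of $B$, and let $w$ be the squared maximal minors of the remaining matrix. This Gaussian weight is the indicator of the spanning trees of the multigraph, so $Z_0=N_1$.

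A two-defect spanning tree consists of a three-component hyperforest and two more graph edges. Thus $R\le\binom{2m}2N_3/N_1$. Find an initial hypertree by Lovász's algorithm [2], and apply Theorem 1(b).

**(d)** A hyperforest has an odd number of components, each of odd size. If there are at least three, group them into three odd parts. An edge meeting all three parts extends the hyperforest.

Hence a spanning hypertree exists, and every three-component hyperforest is obtained from one by deleting an edge. So $N_3\le\frac{n-1}2N_1$, and (c) applies.

In a Steiner triple system every pair lies in exactly one edge, and $n$ is odd. Let $P_1,P_2,P_3$ be odd parts, and suppose no edge meets all three. Then every edge contains either zero or two pairs joining $P_1$ to $P_2$. This is impossible, since the number of such pairs, $|P_1||P_2|$, is odd. $\square$

**Part (a) fails for 4-uniform hypergraphs unless NP = RP.** For 3-graphs of maximum degree three, it is NP-hard to approximate the maximum number $\kappa$ of disjoint edges within some constant factor, by [13] and the PCP theorem. Such a 3-graph with $m$ edges has $\kappa\ge m/7$.

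Add one common vertex to every edge, as in Thomassen's reduction described in [1]. The hyperforests of the new hypergraph are the sets of disjoint triples, so
$$\lambda^\kappa\le\mathcal Z(\lambda)\le(3m+1)2^m\lambda^\kappa\qquad(\lambda\ge1).$$
For a large enough constant $\lambda$, an FPRAS for $\mathcal Z(\lambda)$ would approximate $\kappa$ within the forbidden factor.

## 6. Proof of Theorem 4

The model sums over orientations of a 4-regular graph in which every in-degree is even. The half-edges at each vertex are labelled $1,2,3,4$. A vertex has weight $a$, $b$ or $c$ if its incoming and outgoing half-edges form the partition $12|34$, $13|24$ or $14|23$, respectively. Sources and sinks have weight $d$. The weight of an orientation is the product of its vertex weights.

**The weight is Gaussian.** Take half-edges as elements and edges as lines. Fix an Eulerian orientation, and let a set $U$ specify the half-edges whose direction is reversed. Let $w(U)$ be the product of the resulting vertex weights, with weight zero for odd in-degree. Then $Z_0$ is the partition function.

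At each vertex, the four complementary pairs of even subsets,
$$\{\varnothing,1234\},\quad\{12,34\},\quad\{13,24\},\quad\{14,23\},$$
have weights $w_0,w_1,w_2,w_3$, which are $a,b,c,d$ in some order. By hypothesis each is at most the sum of the other three, so they are the side lengths of a plane quadrilateral. We can therefore choose complex numbers $\omega_{ij}$ such that $w_0|\omega_{ij}|^2$ is the weight of $\{i,j\}$ and
$$|\omega_{12}\omega_{34}-\omega_{13}\omega_{24}+\omega_{14}\omega_{23}|=1 .$$
The squared moduli of the coefficients of $\sqrt{w_0}\exp\omega$ are then the local weights. The product of these forms over all vertices is Gaussian by (G1). The algorithm evaluates only $w$, so it never needs the phases.

**The ratio is polynomial.** The vertex weight equals
$$d\cdot\mathbf 1[\text{even in-degree}]+\sum_P\eta_P\,\mathbf 1[\text{each pair of }P\text{ has one half-edge in and one out}],$$
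where $P$ runs over the three pairings and
$$\eta_{12|34}=\tfrac{b+c-a-d}2,\qquad\eta_{13|24}=\tfrac{a+c-b-d}2,\qquad\eta_{14|23}=\tfrac{a+b-c-d}2 .$$
All coefficients are nonnegative.

Expand the product over vertices. Each term counts the solutions of a linear system over $\mathbb F_2$ in the half-edge directions. Prescribing two defective edges changes only the right-hand side of this system.

The defect-free system is solvable: split each vertex that received a pairing into two vertices of degree two, and take an Eulerian orientation. So each system with defects has at most as many solutions as the defect-free one. Hence $R\le\binom m2$, and Theorem 1(b) applies. $\square$
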